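# Double Hashing Matches Uniform Hashing Up to a Full Table

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper considers a hash table with $n$ slots, in which each key has a random probe sequence and takes the first empty slot on it. Double hashing is known to match ideal uniform hashing at every fixed load factor below one. The paper focuses on the remaining regime, in which the table is allowed to fill completely. The first result is that, for every $1\le m\le n$, an insertion made with $m$ slots empty takes $(1\pm n^{-1/4+o(1)})\frac{n+1}{m+1}$ expected probes. This holds for double hashing in tables of prime size, and for every scheme with pairwise uniform probes. Subsequently, the entire order in which double hashing fills the table is shown to be contiguous to a uniformly random order, at a total variation distance that tends to an explicit constant near $0.26$. The proof uses Lipschitz and concentration estimates resembling those in the study of serial dictatorship.

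## 1 Introduction

This paper studies the cost of filling an open-addressed hash table. There are $n$ slots, keys arrive one at a time, and each key inspects slots in a random order until it finds an empty one. In *uniform hashing*, this order is a uniformly random permutation, and an insertion with $m$ empty slots takes $(n+1)/(m+1)$ expected probes. The standard practical substitute is *double hashing* [1, 5, 11], which dates from 1968. It draws only a start $h$ and a step $g$, and probes $h,h+g,h+2g,\dots$ modulo a prime $n$.

Whether the two methods perform alike is a classical question. Guibas and Szemerédi [8] proved that they do up to a load factor of about $0.319$. Lueker and Molodowitch [12] extended this to every fixed load factor below one, and report that Ajtai, Guibas, Komlós and Szemerédi had obtained the same extension.

However, a fixed load factor accounts for only $O(n)$ of the roughly $n\ln n$ probes needed to fill a table. About half of these probes are made by the last $\sqrt n$ keys. For those keys, the best bound we know of is $O(\frac nm\log(2m))$, which follows from Chebyshev's inequality. To our knowledge, it has been open whether double hashing has cost $O(n/m)$ throughout, and whether it fills a table in $O(n\log n)$ expected probes.

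Open addressing is a serial dictatorship: keys are candidates, slots are institutions of capacity one, and probe sequences are i.i.d. preference lists. In their work on biased admissions, Celis, Kumar, Vishnoi and Xu [4, Section 7.1] show that this mechanism is Lipschitz. One additional seat diverts candidates along a single chain, so the remaining capacities of the two runs never differ by more than a unit. They combine this property with bounded differences and random subsampling. Some of our estimates for hashing have a similar form.

**Our contributions.** We ask whether double hashing remains equivalent to uniform hashing until the last slot is taken.

Our first result answers this affirmatively for every pairwise uniform scheme, with a relative error that is polynomially small at all loads (Theorem 4.1). It gives the average search cost of a full table to within $o(1)$, and the limit law of the longest probe sequence (Corollary 4.2). The main new step is a contraction. Under a suitable coupling, the difference between two tables shrinks in proportion to the number of empty slots.

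Our second result determines exactly how well the two methods can be distinguished by an observer who sees the whole order in which slots are filled (Theorem 4.3).

## 2 Other Related Work

The closest work is [12]. The idea of coupling double hashing to a uniformly random table is due to that paper. So is the use of the fact that, in such a table, all empty slots are about equally likely to be filled next. Schmidt and Siegel [15] treat hash functions of limited independence and more general probe sequences, again at a fixed load factor. Mitzenmacher [14] proves a similar equivalence for balanced allocations.

**Min-wise independence.** Broder, Charikar, Frieze and Mitzenmacher [3] show that, under a random affine map, an element of an $m$-set can come first with probability of order $(\log m)/m$. Bohman, Cooper and Frieze [2] show that this probability is close to $1/m$ for random sets. Lemma 6.4(b) below is an estimate of their type. The difficulty in our setting is that the set is produced by the hashing process itself.

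**Other probing schemes.** Yao [17] proved that uniform hashing has asymptotically optimal average search cost among greedy schemes. Farach-Colton, Krapivin and Kuszmaul [6] showed that its worst-case expected insertion cost can be beaten. Gonnet [7] found its longest probe sequence in a full table. At load $1-\varepsilon$, Hu et al. [10] bound the cost of quadratic probing by $\varepsilon^{-1-o(1)}$ for $\varepsilon>1/\sqrt{\log n}$, using monotonicity of the occupied set and covariance estimates. Guo, Pettie and Wan [9] prove a bound of $O(\varepsilon^{-2})$ for every fixed offset sequence.

## 3 Model

**Probing schemes.** A scheme is a distribution over orderings $\pi(1),\dots,\pi(n)$ of the slots. The *rank* of slot $x$ is $r(x)=\pi^{-1}(x)$, and $x$ *precedes* $y$ if $r(x)<r(y)$. Keys draw their lists independently and are never moved or deleted. Let $V_m$ be the set of empty slots after $n-m$ insertions. The next key makes $T_m=\min_{x\in V_m}r(x)$ probes.

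**Pairwise uniformity.** A scheme is *pairwise uniform* if
$$\Pr[\pi(i)=x,\ \pi(j)=y]=\frac1{n(n-1)}\qquad\text{for all } i\ne j,\ x\ne y.$$
In double hashing, $n$ is prime and $\pi(i)=h+(i-1)g$, with $(h,g)$ uniform in $\mathbb Z_n\times\mathbb Z_n^*$. This scheme is pairwise uniform.

Under uniform hashing, the slots are filled in a uniformly random order. We write $U_m$ for its set of empty slots.

**Shares and imbalance.** For a set $C$ and any slot $x$, define the *share*
$$w_C(x)=\Pr[x\text{ precedes every slot of }C\setminus\{x\}].$$
Thus $w_V(x)$, for $x\in V$, is the probability that $x$ is filled next when $V$ is the set of empty slots. The *imbalance* of an $m$-set $V$ is
$$\Delta(V)=\sum_{x\in V}\Big|w_V(x)-\frac1m\Big|.$$
We write $C+z$ and $C-z$ for adding and removing a slot.

## 4 Theoretical Results

We first state the results on insertion cost and on the filling order, and then outline their proofs.

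**Insertion cost at every load.** Let $\epsilon_n=n^{-1/4}\log^{13}n$.

**Theorem 4.1.** *For every pairwise uniform scheme and every $1\le m\le n$,*
$$\mathbb E[T_m]=\big(1\pm O(\epsilon_n)\big)\frac{n+1}{m+1}.$$
*The law of $T_m$ is within total variation distance $O(\epsilon_n)$ of its law under uniform hashing. Moreover, the two processes can be coupled so that $\mathbb E|V_m\setminus U_m|=O(\epsilon_n m)$ for all $m$. The implied constants are absolute.*

Uniformity of individual probes is not enough, as linear probing shows [11].

**Corollary 4.2.** *Fill a table completely using any pairwise uniform scheme. The expected average cost of a successful search is $\ln n+\gamma-1+o(1)$, where $\gamma$ is Euler's constant. For each $0<t<1$,*
$$\Pr\Big[\max_m T_m\le tn\Big]\longrightarrow\prod_{m\ge1}\big(1-(1-t)^m\big).$$

In particular, the longest probe sequence has mean $(0.6315\ldots+o(1))n$, the value found in [7] for uniform hashing.

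**The order in which slots are filled.** Let $Q_n$ be the law of the filling order under double hashing, and let $P_n$ be the uniform law on orders. With $\varphi$ denoting Euler's totient function, define
$$\sigma^2=\sum_{s\ge2}\varphi(s)\sum_{j\ge2}\left(\frac1{(js-j+1)(js-j+2)}-\frac1{js(js+1)}\right).\tag{1}$$

**Theorem 4.3.** *As $n\to\infty$ through the primes, $\log(dQ_n/dP_n)$ converges in law under $P_n$ to $\mathcal N(-\sigma^2/2,\sigma^2)$. Consequently, $P_n$ and $Q_n$ are mutually contiguous: a sequence of events has probability tending to zero under one if and only if it does under the other. Further,*
$$d_{\rm TV}(P_n,Q_n)\longrightarrow 2\Phi(\sigma/2)-1,$$
*where $\Phi$ is the standard normal distribution function.*

Numerically, $\sigma^2\approx0.45$ and the limiting distance is about $0.26$.

Two natural approaches do not give Theorem 4.1.

**(i) Treating every table alike.** By [3], some sets of empty slots have very uneven shares. One has to show that the process avoids such sets.

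**(ii) Using the Lipschitz property alone.** Inserting the same key into two tables never increases their difference. To keep one of them uniformly random, its step must be corrected with probability $\Delta(U_m)/2$. By Lemma 6.4, the expected number of corrections is at most $\sqrt n$, up to logarithmic factors. This bound says nothing once fewer than $\sqrt n$ slots are empty.

**Outline of the proofs.** We track the relative difference $\theta=|V_m\setminus U_m|/m$. In one step, its expectation rises by at most $\Delta(V_m)/m$. If $\Delta(V_m)$ were of order $\theta$, the relative difference could grow polynomially as the table fills. The main lemma shows that the term linear in $\theta$ cancels.

**Lemma 4.4 (Informal; see Lemma 6.6).** *For almost every $m$-set $U$, and every $m$-set $V$ at relative distance $\theta$ from it, $\Delta(V)$ is at most of order $\Delta(U)+n^{-1/4}+\theta^{3/2}+\theta m^{-1/2}$, up to logarithmic factors.*

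Both $U$ and $V$ arise from $C=U\cap V$ by opening $\theta m$ more slots. We show that *any* $\theta m$ new slots take nearly the same share from most members of $C$. The total deviation from this rule has Lipschitz constant about $\theta/m$ as a function of $C$. This is small enough for a union bound over all choices of the new slots.

For Theorem 4.3, the likelihood ratio is a product of normalized shares. We show that the last insertions contribute little to it, and apply a martingale central limit theorem.

## 5 Pseudocode for the Coupling

**Algorithm 1.** Set $U_n=V_n=[n]$. For $m=n,n-1,\dots,1$:

1. Choose a bijection $\psi:U_m\to V_m$ that fixes $U_m\cap V_m$.
2. Draw $X$ uniformly from $U_m$, and $X'$ from $V_m$ with probabilities $w_{V_m}$. Couple them maximally, so that $\Pr[X'\ne\psi(X)]=\Delta(V_m)/2$.
3. Set $U_{m-1}=U_m-X$ and $V_{m-1}=V_m-X'$.

Each of the two sequences has its correct law.

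## 6 Proofs

Section 6.1 establishes the Lipschitz and concentration properties of shares. Section 6.2 proves Theorem 4.1 and its corollary, and Section 6.3 proves Theorem 4.3. We assume that $n$ is large, and $\lesssim$ hides absolute constants.

**Preliminary concentration bounds.** We use the standard forms of the bounded differences and Efron–Stein inequalities for random subsets.

**Lemma 6.1.** *Let $C$ be a uniform $c$-subset of a finite set $R$, with $0<c<|R|$, and let $F$ be a real function of $C$.*

*(a) If exchanging one element changes $F$ by at most $\beta$, then $\Pr[|F-\mathbb EF|\ge t]\le2e^{-t^2/(2c\beta^2)}$.*

*(b) $\operatorname{Var}F\le\frac c2\,\mathbb E\big(F(C'+z)-F(C'+z')\big)^2$, where $C'$ is a uniform $(c-1)$-subset and $z,z'$ are distinct uniform elements of $R\setminus C'$.*

*Proof.* Reveal the elements of $C$ one by one. Couple the outcomes $z$ and $z'$ of a given step by transposing $z$ and $z'$. The two final sets are then equal, or are $C'+z$ and $C'+z'$. Hence each martingale increment is at most $\beta$ in absolute value, and Azuma's inequality gives (a). By Jensen's inequality, each increment has variance at most half the expectation in (b). Summing gives (b). ∎

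When $c\in\{0,|R|\}$, the function $F$ is constant and no bound is needed.

### 6.1 Properties of the shares

Fix $m$, and set
$$L=100\ln n,\qquad K=\min\{n,\lceil Ln/m\rceil\},\qquad b=K/n\le 2L/m.$$
Call a slot *early* if its rank is at most $K$. A given slot is early with probability $b$. Two given slots are both early with probability at most $b^2$.

Define the truncated share
$$\bar w_C(x)=\Pr[x\text{ is early and precedes every slot of }C\setminus\{x\}].$$
For $Y$ disjoint from $C+x$, define the *loss*
$$\ell_{C,Y}(x)=\bar w_C(x)-\bar w_{C\cup Y}(x).$$
This is the probability that $x$ is early, precedes $C\setminus\{x\}$, and is preceded by some member of $Y$.

**Lipschitz properties.** The next lemma resembles the one-seat comparison of [4], but concerns a single key and averages over its list.

**Lemma 6.2.** *For $Y$ disjoint from $C+x$, we have $0\le\ell_{C,Y}(x)\le|Y|b^2$. For disjoint $C,Y$ and $z\notin C\cup Y$,*
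$$\sum_{x\in C}\big|\ell_{C,Y}(x)-\ell_{C+z,Y}(x)\big|\le|Y|b^2.$$

*Proof.* The event defining $\ell_{C,Y}(x)$ forces $x$ and some member of $Y$ to be early. This gives the first bound.

The term indexed by $x$ in the sum is the probability that this event occurs and that $z$ also precedes $x$. A key has only one first choice in $C$, so these events are disjoint. Each forces $z$ and some member of $Y$ to be early. ∎

**Concentration bounds.**

**Lemma 6.3.** *Let an event $\mathcal E$ and an integer $0\le\kappa\le K$ be determined by the list $\pi$, and put*
$$F(C)=\Pr_\pi[\mathcal E\text{ holds and the first }\kappa\text{ probes miss }C].$$
*Let $C$ be a uniform $c$-subset of $R\subseteq[n]$, where $c\le m$ and $|R|\ge n-m-1$.*

*(a) If $m\le\sqrt n$, then $\operatorname{Var}F\lesssim L^3\Pr[\mathcal E]/n$.*

*(b) Suppose that $x\notin R$, and that on $\mathcal E$ the slot $x$ is early and $\kappa=r(x)-1$. Then, for every $m$,*
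$$m^2\operatorname{Var}F\lesssim L^4\min\{1/m,\ m/n\}\le L^4n^{-1/2}.$$

*Proof.* Fix a $(c-1)$-set $C'$. Let $\mathcal E'$ be the event that $\mathcal E$ holds and the first $\kappa$ probes miss $C'$. Put $t(z)=\Pr[\mathcal E',\ r(z)\le\kappa]$ for every $z\in[n]$. Then $F(C'+z)=\Pr[\mathcal E']-t(z)$.

(a) Let $a$ be $t$ minus its average over $[n]$, and let $S_k=\sum_{i\le k}a(\pi(i))$. By pairwise uniformity, each summand has second moment $\|a\|_2^2/n$, and distinct summands have nonpositive expected product. A sum of $j$ summands therefore has second moment at most $j\|a\|_2^2/n$.

We now use the Rademacher–Menshov argument. Each interval $[1,k]$ with $k\le K$ is a disjoint union of at most $1+\log_2K$ dyadic intervals. Applying Cauchy–Schwarz and summing over all dyadic intervals in $[1,K]$ gives
$$\mathbb E\max_{k\le K}S_k^2\le(1+\log_2K)^2\,b\,\|a\|_2^2.$$
Consequently,
$$\|a\|_2^2=\sum_za(z)t(z)=\mathbb E[1_{\mathcal E'}S_\kappa]\lesssim L\sqrt{b\Pr[\mathcal E]}\,\|a\|_2,$$
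so $\|a\|_2^2\lesssim L^2b\Pr[\mathcal E]$. Since $|R\setminus C'|\ge n/2$, Lemma 6.1(b) gives
$$\operatorname{Var}F\lesssim mL^2b\Pr[\mathcal E]/n\lesssim L^3\Pr[\mathcal E]/n.$$

(b) For $z\in R$, we have $0\le t(z)\le b^2$. Lemma 6.1(b) gives $\operatorname{Var}F\le mb^4\lesssim L^4/m^3$. This is the claim when $m>\sqrt n$. For $m\le\sqrt n$, use (a) with $\Pr[\mathcal E]\le b$. ∎

Write $\bar\Delta(U)=\sum_{x\in U}|\bar w_U(x)-1/m|$.

**Lemma 6.4.** *Let $U$ be a uniform $m$-set and $X$ a uniform element of it.*

*(a) $\mathbb E(mw_U(X)-1)^2\lesssim L^4\min\{1/m,m/n\}$, and the same holds for $\bar w$. In particular, $\mathbb E\Delta(U)$ and $\mathbb E\bar\Delta(U)$ are $O(L^2n^{-1/4})$.*

*(b) With probability $1-O(n^{-90})$, every $y\notin U$ satisfies $\bar w_U(y)\ge1/m-O(L^3m^{-3/2})$.*

*Proof.* Fix $x$, and let $C$ be a uniform $c$-subset of $[n]-x$, where $c\in\{m-1,m\}$. The rank of $x$ is uniform. Given the list, the ranks of $C$ form a uniform subset of the other ranks. Hence $\mathbb Ew_C(x)=1/(c+1)$.

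If $K=n$, then $w=\bar w$. Otherwise $m>L$, and
$$0\le\mathbb E[w_C(x)-\bar w_C(x)]\le(1-b)^c\le e^{-L/2}=n^{-50}.$$

Part (a) follows by conditioning on $X=x$ and applying Lemma 6.3(b). For (b), condition on $y\notin U$, apply Lemma 6.1(a) with $\beta=b^2$ and $t=b^2\sqrt{2mL}$, and take a union bound over $y$. ∎

**New slots take their share evenly.**

**Lemma 6.5.** *There are numbers $\lambda_D$, depending only on $n,m,D$, such that a uniform $m$-set $U$ has the following property with probability $1-O(n^{-90})$. For every $1\le D\le m/2$, every $C\subseteq U$ of size $m-D$, and every $D$-set $Y\subseteq[n]\setminus C$,*
$$H_Y(C):=\sum_{x\in C}\big|\ell_{C,Y}(x)-\lambda_D\big|\lesssim L^2n^{-1/4}+L^3(D/m)^{3/2}.$$

*Proof.* Fix $D$ and $Y$, and put $c=m-D$ and $\theta=D/m$. First let $C$ be a uniform $c$-subset of $[n]\setminus Y$.

*The mean.* Condition on $x\in C$. Then $C-x$ is a uniform $(c-1)$-subset of $R=[n]\setminus(Y+x)$. Let $q(j)$ be the probability that it misses a given $j$-subset of $R$, with $q(j)=0$ outside $0\le j\le|R|$. Let $J_x$ count the members of $Y$ that precede $x$. The conditional mean of $\ell_{C,Y}(x)$ is
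$$\mu_x=\mathbb E_\pi\big[1\{x\text{ early},\ J_x\ge1\}\;q(r(x)-1-J_x)\big].$$
Define
$$\lambda_D=\mathbb E_\pi\big[1\{x\text{ early}\}\,J_x\,q(r(x)-2)\big]=D\sum_{i=2}^K\frac{(i-1)\,q(i-2)}{n(n-1)}.$$
The last equality uses pairwise uniformity. It shows that $\lambda_D$ does not depend on $x$ or $Y$, and that $0\le\lambda_D\le Db^2$.

The two integrands agree when $J_x\le1$. Otherwise they differ by at most $J_x\le J_x(J_x-1)$. Let $J$ count the early members of $Y$. Exactly $K$ slots are early, and $J_x\le J$ for each of them. Therefore
$$\sum_{x\notin Y}|\mu_x-\lambda_D|\le K\,\mathbb E[J(J-1)]\le nD^2b^3.$$
By Lemma 6.3(b), the conditional standard deviation of $\ell_{C,Y}(x)$ is $O(L^2n^{-1/4}/m)$. Also, $\Pr[x\in C]=c/(n-D)\le2m/n$. Summing over $x$ gives
$$\mathbb EH_Y(C)\lesssim L^2n^{-1/4}+L^3\theta^2.$$

*The deviation.* Keep $\lambda_D$ fixed, and regard $H_Y$ as a function of all sets disjoint from $Y$. By Lemma 6.2, adding one slot changes the existing terms by at most $Db^2$ in total. The new term is also at most $Db^2$. An exchange thus changes $H_Y$ by at most $\beta=4Db^2$. Lemma 6.1(a) shows that, except with probability $2e^{-DL}=2n^{-100D}$,
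$$H_Y(C)-\mathbb EH_Y(C)\le\beta\sqrt{2mDL}\lesssim L^{5/2}\theta^{3/2}.$$

*The union bound.* List the elements of $U$ in random order. For each $D$, there are at most $n^D$ choices of the positions omitted from $C$, and at most $n^D$ choices of $Y$. Fix both. Conditional on $C\cap Y=\emptyset$, the set $C$ has the law analyzed above. The total failure probability is therefore at most $\sum_{D\ge1}2n^{-98D}$. ∎

Call $U$ *good* if it has the properties in Lemmas 6.4(b) and 6.5.

**Lemma 6.6.** *If $U$ is good, then every $m$-set $V$ with $\theta=|V\setminus U|/m\le1/2$ satisfies*
$$\Delta(V)\lesssim\bar\Delta(U)+L^2n^{-1/4}+L^3\theta\big(\theta^{1/2}+m^{-1/2}\big).$$

*Proof.* The shares of $V$ sum to one and dominate the truncated shares. Hence
$$\Delta(V)\le2\sum_{x\in V}\big(1/m-\bar w_V(x)\big)^+.$$
This proves the claim if $V=U$. Otherwise put $C=U\cap V$, $Y=V\setminus U$ and $Y'=U\setminus V$, and let $D=|Y|=|Y'|$.

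For $x\in C$, we have $\bar w_U(x)-\bar w_V(x)=\ell_{C,Y}(x)-\ell_{C,Y'}(x)$. The same number $\lambda_D$ serves for both $Y$ and $Y'$. So the terms with $x\in C$ sum to at most
$$\bar\Delta(U)+H_Y(C)+H_{Y'}(C),$$
and Lemma 6.5 bounds the last two quantities.

For $y\in Y$, Lemmas 6.2 and 6.4(b) give
$$\bar w_V(y)\ge\bar w_{U\cup(Y-y)}(y)\ge\bar w_U(y)-Db^2\ge\frac1m-O(L^3m^{-3/2})-Db^2.$$
These terms sum to $O(L^3\theta m^{-1/2}+L^2\theta^2)$. ∎

### 6.2 Proof of Theorem 4.1 and its corollary

Run Algorithm 1, and put $D_m=|V_m\setminus U_m|$ and $\theta_m=D_m/m$.

#### Step 1: Bounding the distance between the tables

The sets $V_m-X'$ and $V_m-\psi(X)$ differ by at most one exchange. Therefore
$$D_{m-1}\le D_m-1\{X\notin V_m\}+1\{X'\ne\psi(X)\}.$$
The event $X\notin V_m$ has conditional probability $D_m/m$. For $m\ge2$, it follows that
$$\mathbb E[\theta_{m-1}\mid\text{past}]\le\theta_m+\frac{\Delta(V_m)}m.\tag{2}$$

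Let $m_0=\lceil L^8\rceil$. Let $\tilde\theta_m$ be the process $\theta_m$, frozen at the first time it exceeds $L^{-8}$. Suppose that $m>m_0$, the process is not frozen, and $U_m$ is good. Then Lemma 6.6 gives
$$\Delta(V_m)\lesssim\bar\Delta(U_m)+L^2n^{-1/4}+\tilde\theta_m/L.$$
The set $U_m$ is uniform, and $\Delta\le2$ always. Thus (2) and Lemma 6.4(a) imply
$$\mathbb E\tilde\theta_{m-1}\le\Big(1+O\Big(\frac1{Lm}\Big)\Big)\mathbb E\tilde\theta_m+O\Big(\frac{L^2n^{-1/4}}m\Big).$$
Since $\tilde\theta_n=0$ and $\sum_{m\le n}1/m\le L$, we obtain $\mathbb E\tilde\theta_m\lesssim L^3n^{-1/4}$ for all $m\ge m_0$.

If the process has frozen by step $m_0$, or if $V_{m_0}\ne U_{m_0}$, then $\tilde\theta_{m_0}\ge1/m_0$. By Markov's inequality, this has probability $O(L^{11}n^{-1/4})$. The probability that the tables agree at $m_0$ and separate later is at most
$$\sum_{m\le m_0}\mathbb E\Delta(U_m)\lesssim L^{10}n^{-1/4}.$$
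As $\theta_m\le1$, we conclude that
$$\mathbb E\theta_m\lesssim L^{11}n^{-1/4}\qquad(1\le m\le n).\tag{3}$$

#### Step 2: Bounding the tail of $T_m$

Apply one fresh list to both tables. It makes $T_m$ probes in $V_m$ and, say, $T'_m$ probes in $U_m$. Since $U_m$ is uniform and independent of the list, $T'_m$ has exactly its law under uniform hashing.

Fix $1\le k\le n$ and put $\mu=mk/n$. We claim that
$$\Pr[T_m>k]\le e^{-\mu/8}+\frac{16\,\mathbb E\theta_m}\mu.\tag{4}$$
Condition on both tables. By pairwise uniformity, the number of the first $k$ probes that land in a fixed set has variance at most its mean.

If $\theta_m>1/4$, Chebyshev's inequality bounds the probability of missing $V_m$ by $1/\mu\le4\theta_m/\mu$.

Suppose instead that $\theta_m\le1/4$. If the probes miss $V_m$, then either fewer than $\mu/2$ of them land in $U_m$, or at least $\mu/2$ land in $U_m\setminus V_m$. The second count has mean $\theta_m\mu$, so the second event has conditional probability at most $16\theta_m/\mu$. The first event has unconditional probability at most $e^{-\mu/8}$, by the Chernoff bound for hypergeometric variables. This proves (4). The same bound holds for $T'_m$, since $\Pr[T'_m>k]\le e^{-\mu}$.

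#### Step 3: Bounding the expected cost

If $T_m\ne T'_m$, then either a slot of $U_m\triangle V_m$ is early or no slot of $U_m$ is early. Hence
$$\Pr[T_m\ne T'_m]\le2b\,\mathbb ED_m+e^{-L}\lesssim L^{12}n^{-1/4}.$$
This is the total variation bound.

For $K\le k<n$, we have $\mu\ge L$. Using (3) and (4),
$$|\mathbb ET_m-\mathbb ET'_m|\le K\Pr[T_m\ne T'_m]+\sum_{k=K}^{n-1}\big(\Pr[T_m>k]+\Pr[T'_m>k]\big)\lesssim\frac nmL^{13}n^{-1/4}.$$
Since $\mathbb ET'_m=(n+1)/(m+1)$, Theorem 4.1 follows. ∎

*Proof of Corollary 4.2.* A search for a stored key repeats the probes of its insertion. The first claim follows by summing Theorem 4.1 over $m$ and dividing by $n$.

For the second claim, fix $m$ and $t$. Then $K=n$ for large $n$. Let $F(U)$ be the probability that the first $\lfloor tn\rfloor$ probes miss $U$. We have $\mathbb EF(U_m)\to(1-t)^m$, and $\operatorname{Var}F(U_m)\to0$ by Lemma 6.3(a). By (3), $\Pr[V_m\ne U_m]\to0$.

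Given all earlier insertions, the probability that $T_m>tn$ is $F(V_m)$. It therefore tends to $(1-t)^m$ in probability. Successive conditioning shows that, for fixed $M$,
$$\Pr\Big[\max_{m\le M}T_m\le tn\Big]\to\prod_{m\le M}\big(1-(1-t)^m\big).$$
By (3) and (4), $\sum_{m>M}\Pr[T_m>tn]=O_t(e^{-tM/16})+o(1)$. Letting $M\to\infty$ completes the proof. ∎

### 6.3 Proof of Theorem 4.3

We work under $P_n$. Let $X_m$ be the slot removed from $U_m$, and put $Z_m=mw_{U_m}(X_m)-1$. Then $Z_n,Z_{n-1},\dots,Z_1$ are martingale differences, and
$$\frac{dQ_n}{dP_n}=\prod_m(1+Z_m).$$
We will show that $\mathbb E\sum_mZ_m^2=O(1)$ and that, in probability,
$$\max_m|Z_m|\to0,\qquad\sum_mZ_m^2\to\sigma^2.\tag{5}$$
Under these conditions, McLeish's martingale central limit theorem [13] states that $\sum_mZ_m$ converges in law to $\mathcal N(0,\sigma^2)$.

Put $N=n-1$. The rank of a slot $x$ is uniform and independent of the step $g$. For $x\notin C$, this gives
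$$n\,w_C(x)=\sum_{k=0}^NF_k,\qquad F_k=\frac1N\sum_{g\ne0}1\{(x+g[k])\cap C=\emptyset\},\tag{6}$$
where $[k]=\{1,\dots,k\}$. For $\rho\in\mathbb Z_n^*$, let $I_{k,l}(\rho)=|[k]\cap\rho[l]|$.

#### Step 1: Bounding the contribution of the last insertions

By Lemma 6.4(a), $\sum_{m\le n^{1/3}}\mathbb EZ_m^2=o(1)$.

Let $m>n^{1/3}$, and put $p=m/n$ and $c=m-1$. By translation invariance we may take $x=0$, with $C$ a uniform $c$-subset of $\mathbb Z_n^*$. Put $q(j)=\binom{N-j}c/\binom Nc$ for $0\le j\le N-c$, and $q(j)=0$ for larger $j$. Then
$$\operatorname{Var}F_k=\mathbb E_\rho\,q\big(2k-I_{k,k}(\rho)\big)-\mathbb E\,q(2k-I').$$
Here $\rho$ is uniform, and $I'$ is the size of the intersection of $[k]$ with a uniform $k$-subset of $\mathbb Z_n^*$. Both intersections have mean size $k^2/N$.

For $k\le j\le N-c$,
$$0\le q(j)-2q(j+1)+q(j+2)=\binom{N-j-2}{c-2}\Big/\binom Nc\le p^2e^{-pk/2},$$
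and the second difference vanishes for larger $j$. So, on $0\le i\le k$, the function $q(2k-i)$ is an affine function of $i$ plus a remainder between $0$ and $p^2e^{-pk/2}i^2$. The affine parts cancel, leaving
$$\operatorname{Var}F_k\le\frac{p^2e^{-pk/2}}N\sum_\rho I_{k,k}(\rho)^2.$$

The sum counts the solutions of $ij'\equiv i'j\pmod n$ in $[k]^4$. Given $i$ and $j'$, the integer $i'j$ has at most $1+k^2/n$ possible values. Each has $O(k^{1/4})$ divisors. Hence the sum is $O(k^{9/4}(1+k^2/n))$.

By (6) and Minkowski's inequality,
$$\mathbb EZ_m^2\le p^2\Big(\sum_k\sqrt{\operatorname{Var}F_k}\Big)^2\lesssim p^{-1/4}\Big(\frac1n+\frac1{m^2}\Big).$$
Thus, for every fixed $0<\delta\le1/2$,
$$\sum_{m\le2\delta n}\mathbb EZ_m^2\lesssim\delta^{3/4}+o(1).\tag{7}$$
Taking $\delta=1/2$ gives $\mathbb E\sum_mZ_m^2=O(1)$.

#### Step 2: Approximating the other insertions

Give the slots independent uniform labels $\tau_x\in[0,1]$, and fill them in decreasing order of label. Write $Z(x)=Z_m$ when $X_m=x$. Except with exponentially small probability, at most $2\delta n$ labels are below $\delta$. Since $|Z_m|\le n$, the bound (7) also holds for $\mathbb E\sum_{x:\tau_x<\delta}Z(x)^2$.

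Now condition on $\tau_x=p\ge\delta$, and put $\alpha=1-p$. Constants may depend on $\delta$ from here on. In (6), take $C=\{z:\tau_z<p\}$. The variables $\xi_z=1\{z\in C\}-p$, for $z\ne x$, are independent and centered. Let $M$ be their average. Expanding $\prod_{i\le k}(\alpha-\xi_{x+ig})$ gives $F_k=\alpha^k-k\alpha^{k-1}M+G_k$, where
$$G_k=\frac1N\sum_{g\ne0}\ \sum_{A\subseteq[k],\,|A|\ge2}(-1)^{|A|}\alpha^{k-|A|}\prod_{z\in x+gA}\xi_z.$$
Products over distinct sets are orthogonal. Writing $I=I_{k,l}(\rho)$, we get
$$\mathbb E[G_kG_l]=\frac1N\sum_\rho\alpha^{k+l}\Big(\alpha^{-I}-1-\frac{pI}\alpha\Big).\tag{8}$$
At most $k^2$ values of $\rho$ have $I_{k,k}(\rho)>0$. Hence
$$\|G_k\|_2\le k\alpha^{k/2}/\sqrt N.\tag{9}$$

Let $G=\sum_kG_k$, so that $\|G\|_2=O(n^{-1/2})$. Up to an exponentially small error, $nw_C(x)=1/p-M/p^2+G$. In particular, $|G|=O(n)$. Also, $(|C|+1)/n=p+M+O(1/n)$. Multiplying these expressions gives
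$$Z(x)=pG+MG-M^2/p^2+O\big((1+|G|)/n\big).$$
By Hoeffding's inequality, $|M|\le n^{-1/3}$ except with superpolynomially small probability. Therefore $\|Z(x)-pG\|_2=O(n^{-2/3})$.

For a fixed integer $B$, define
$$\tilde Z(x)=1\{\tau_x\ge\delta\}\;\tau_x\sum_{k\le B}G_k.$$
The last estimate, together with (7) and (9), yields
$$\lim_{\delta\to0}\ \limsup_{B\to\infty}\ \limsup_{n\to\infty}\ \mathbb E\sum_x\big(Z(x)-\tilde Z(x)\big)^2=0.\tag{10}$$

#### Step 3: Computing the sum of squares

Fix $\delta$ and $B$, and allow constants to depend on both.

*The mean.* Let $n>B^2$ and $k,l\le B$. Nonzero terms of (8) come only from $\rho=u/v$ with coprime positive integers $u,v\le B$. These fractions are distinct modulo $n$. For such a fraction, $I$ counts the integers $j\ge1$ with $ju\le k$ and $jv\le l$. Moreover,
$$\alpha^{-I}-1-pI/\alpha=\sum_{j=1}^Ip\,(\alpha^{-j}-\alpha^{-1}).$$
Thus $\mathbb E\sum_x\tilde Z(x)^2$ converges to a number $\sigma_{\delta,B}^2$.

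All terms are nonnegative, and $p^2\sum_{k\ge ju,\,l\ge jv}\alpha^{k+l}=\alpha^{j(u+v)}$. As $B\to\infty$ and $\delta\to0$, monotone convergence gives
$$\sigma_{\delta,B}^2\ \uparrow\sum_{\gcd(u,v)=1}\ \sum_{j\ge2}\int_0^1(1-\alpha)\big(\alpha^{j(u+v-1)}-\alpha^{j(u+v)-1}\big)\,d\alpha.$$
There are $\varphi(s)$ coprime pairs with $u+v=s$, so this is the series (1). It converges because the difference in parentheses in (1) is $O(j^{-2}s^{-3})$.

*The variance.* Fix $x\ne x'$ and condition on their labels. From $\tilde Z(x)$, discard the $O(1)$ steps $g$ for which $x'\in x+g[B]$. Do the same with $x$ and $x'$ exchanged. This changes each variable by $O(1/n)$.

Expand a product of four of the resulting variables. Each term is $O(n^{-4})$ and involves four sets of the form $x+gA$ or $x'+g'A'$. Its mean vanishes unless every point of their union lies in at least two of them. Any such set meets only $O(1)$ others. The surviving terms are therefore of two kinds:

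- The intersection graph of the four sets is connected. There are $O(n)$ such terms.
- The sets form two disjoint pairs of equal sets. There are $O(n^2)$ such terms.

In particular, $\mathbb E\tilde Z(x)^4=O(n^{-2})$.

An equality $x+gA=x'+g'A'$ with $|A|\ge2$ gives two equations
$$ig-i'g'=x'-x=jg-j'g',\qquad i\ne j.$$
If $(j,j')=t(i,i')$, then $t\ne1$ and $x'-x=t(x'-x)$, which is impossible. So the equations determine $(g,g')$, and there are only $O(1)$ such equalities.

It follows that, apart from $O(n)$ terms, only pairs with a common center contribute to the mixed fourth moment. Up to another $O(n)$ terms, they give the product of the two second moments. Restoring the discarded steps costs $O(n^{-5/2})$ by Hölder's inequality. Averaging over the two independent labels gives
$$\operatorname{Cov}\big(\tilde Z(x)^2,\tilde Z(x')^2\big)=O(n^{-5/2}).$$
Hence $\sum_x\tilde Z(x)^2\to\sigma_{\delta,B}^2$ in probability. The fourth moment bound gives $\max_x|\tilde Z(x)|\to0$ in probability. Now (10) and the triangle inequality in $\ell^2$ prove (5).

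#### Step 4: Taking the limit of the likelihood ratio

By (5),
$$\log\frac{dQ_n}{dP_n}=\sum_mZ_m-\frac12\sum_mZ_m^2+o_P(1).$$
This converges in law to $W\sim\mathcal N(-\sigma^2/2,\sigma^2)$. Le Cam's first lemma [16, Chapter 6] gives mutual contiguity whenever the likelihood ratio has a strictly positive limit of mean one, as $e^W$ is. Finally,
$$d_{\rm TV}(P_n,Q_n)=\mathbb E\Big(1-\frac{dQ_n}{dP_n}\Big)^+\longrightarrow\mathbb E(1-e^W)^+=2\Phi(\sigma/2)-1.\qquad∎$$

## 7 Conclusion, Limitations, and Future Work

This paper shows that pairwise uniform probes reproduce the insertion costs of uniform hashing at every load, including the last insertion. For double hashing, every property of the filling order that holds with high probability under uniform hashing carries over, although the two laws stay a constant distance apart.

The results assume independent hash values across keys and no deletions. For double hashing they assume a prime table size. Odd steps in a table of size $2^r$ are not pairwise uniform, and this variant is not covered. We do not claim that the exponent $1/4$ is optimal. A natural extension is to buckets that hold several keys, which correspond to the institutions of larger capacity in [4].
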